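\documentclass[final,1p,times,authoryear]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\x{\mathbf{x}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\New}{New}

\begin{document}
\begin{frontmatter}
\title{Recognizing Sums of Squares: EXPTIME-Hardness and Unconditional Lower Bounds via Mediated Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sum of squares (SOS) decomposition is the standard certificate of nonnegativity for a polynomial, and one can search for it by semidefinite programming. For a polynomial given by its list of terms, the semidefinite program may be exponentially larger than the input. We prove that no algorithm decides the SOS property in time polynomial in the input. The problem is EXPTIME-complete already for nonnegative circuit polynomials with $n$ variables, $n+2$ terms, coefficients $\pm1$ and degree $O(n^2)$. We also prove that in fixed degree $d$ it requires time $N^{\Omega(d)}$ on inputs of length $N$. Neither lower bound rests on an unproved hypothesis. The proofs construct polynomials whose decompositions into binomial squares have to follow an alternating computation.
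\end{abstract}
\end{frontmatter}

\section{Introduction}
A polynomial $f\in\R[\x]=\R[x_1,\ldots,x_n]$ is a {\em sum of squares (SOS)} if $f=\sum_iF_i^2$ for some $F_i\in\R[\x]$. When $f$ has degree $d$, this amounts to the feasibility of a semidefinite program with a matrix of order $\binom{n+d/2}{n}$; see \cite{clr}. This fact underlies the approach to polynomial optimization of \cite{las} and \cite{par}. If $f$ has few terms, however, the program can be far larger than $f$.

Much work has gone into exploiting sparsity. The Newton polytope method of \cite{re78} and the elimination method of \cite{kkw} discard monomials without loss, but may leave exponentially many. The sparse relaxations of \cite{waki} and \cite{tssos} are often much smaller, but their small instances give only sufficient conditions. This leaves a basic question: {\em can one decide whether $f$ is SOS in time polynomial in the length of its list of terms?} One can ask the same in each fixed degree, with an exponent independent of the degree. As far as we know, neither question had been settled, and the problem was not known to be PSPACE-hard. The lower bounds of \cite{od} and \cite{rw} concern a different issue, the bit size of certificates.

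The simplest sparse polynomials are the circuit polynomials of \cite{iw}, whose support consists of the vertices of a simplex and one interior point. By \cite{re89} and \cite{iw}, their SOS property is governed by {\em mediated sets}, in which every point other than a vertex is the average of two other points. The algorithms of \cite{re89} and \cite{har} for these sets enumerate the lattice points of the simplex. \cite{mw} noted the lack of an efficient algorithm and went around it. They allowed rational points, and showed that small mediated sets, and hence short sums of binomial squares, can then be built explicitly by repeated halving.

We use the idea of Magron and Wang in the opposite direction. We first build rational mediated sets of our own design. We then choose a lattice that is fine enough to contain them, but coarse enough to rule out any shortcut. This gives our first main result.

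\begin{theorem}\label{thm:main1}
Deciding whether a nonnegative circuit polynomial with rational coefficients is SOS is {\rm EXPTIME}-complete. It is {\rm EXPTIME}-hard already for circuit polynomials
\[
\x^{2\alpha_0}+\cdots+\x^{2\alpha_n}-\x^{2\beta}\in\Z[x_1,\ldots,x_n]
\]
of degree $O(n^2)$. In particular, for some $\delta>0$, no algorithm decides the SOS property in time $O(2^{N^\delta})$ on inputs of length $N$.
\end{theorem}

Nonnegativity can be decided in polynomial space by \cite{can}. So unless $\mathrm{PSPACE}=\mathrm{EXPTIME}$, the SOS property of a sparse polynomial is strictly harder to decide than the nonnegativity that it certifies. Our second main result concerns fixed degree.

\begin{theorem}\label{thm:main2}
There are constants $\delta>0$ and $d_0$ such that for every $d\ge d_0$, no algorithm decides in time $O(N^{\delta d})$ whether an integer polynomial of degree at most $d$ and length $N$ is SOS.
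\end{theorem}

Thus the exponent must grow linearly with $d$, as it does in the size of the semidefinite program. The closest results that we know are those of \cite{be12,be13} on resolution width and $k$-consistency, which build on the pebble games of \cite{aik}. From them we take the plan of combining a game with the time hierarchy theorem. The use of binomial ideals to simulate machines goes back to \cite{mm}. What is new here is the simulation of a game by the SOS property of a single sparse polynomial.

Section \ref{sec:prelim} fixes notation and recalls alternating computation. Section \ref{sec:med} relates sums of squares to mediated sets in a lattice. We prove Theorem \ref{thm:main1} in Section \ref{sec:circuit} and Theorem \ref{thm:main2} in Section \ref{sec:fixed}.

\section{Preliminaries}\label{sec:prelim}
We write $\N=\{0,1,\ldots\}$ and $\Z_L=\Z/L\Z$. Inequalities between vectors are entrywise. For a polynomial $f$, let $\|f\|_1$ be the sum of the absolute values of its coefficients and $\New(f)$ its Newton polytope. If $f=\sum_iF_i^2$, then $\New(F_i)\subseteq\frac12\New(f)$ for all $i$; see \cite{re78}.

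A polynomial is encoded by the list of its nonzero terms. Our upper bound allows binary exponents, and our lower bounds hold with unary exponents. Algorithms are deterministic multitape Turing machines, and reductions are polynomial-time many-one reductions.

It is convenient to halve all exponents.
\begin{definition}
A {\em circuit polynomial} is a polynomial $f=\sum_{\alpha\in T}c_\alpha\x^{2\alpha}-c\,\x^{2\beta}$, where $T\subseteq\N^n$ is affinely independent with $\#T\ge2$, all $c_\alpha$ are positive, and $\beta\in\frac12\N^n$ lies in the relative interior of $\conv(T)$.
\end{definition}

We call $f$ {\em trivial} if $c=0$, or if $\beta\in\N^n$ and $c<0$. In that case $f$ is a sum of monomial squares. Let $\lambda_\alpha$ be the barycentric coordinates of $\beta$. By Theorem 3.8 of \cite{iw}, a nontrivial $f$ is nonnegative if and only if
\begin{equation}\label{eq:theta}
|c|\le\Theta_f:=\prod_{\alpha\in T}(c_\alpha/\lambda_\alpha)^{\lambda_\alpha}.
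\end{equation}

\begin{definition}
A {\em branching system} is a finite set of positions together with a set of triples $(u;v,w)$ of positions, called {\em moves}. A set $W$ of positions is {\em closed} if every $u\in W$ has a move $(u;v,w)$ with $v,w\in W$. A position is {\em winning} if it lies in a closed set.
\end{definition}

Let $S(m)\ge m$ be a polynomial. By \cite{cks}, every language decidable in time $2^{O(S(m))}$ on inputs of length $m$ is decided by an alternating Turing machine in space $O(S(m))$. We make the usual normalizations. The machine has one tape, which initially holds the input. A step counter makes every computation path from an initial configuration halt. A nonhalting configuration has two successors, which differ at most in the machine state.

The configurations within the space bound form a branching system. An existential configuration $u$ has the move $(u;v,v)$ for each successor $v$. A universal configuration with successors $v,w$ has the move $(u;v,w)$. An accepting configuration has the move $(u;u,u)$, and a rejecting one has none. By induction on the remaining computation time, {\em the initial configuration is winning if and only if the input is accepted}.

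We also use the time hierarchy theorem of \cite{hs}: some language $\mathcal L_0$ is decidable in time $O(2^{3m})$ but not in time $O(2^m)$.

\section{SOS and mediated sets}\label{sec:med}
The results of this section are essentially known. We include short proofs, since we need both the statements and the arguments.

\subsection{Mediated sets in a lattice}
Let $\Lambda$ be a subgroup of $\Q^n$ and let $T\subseteq\Lambda$ be finite. A finite set $M\subseteq\Lambda$ is {\em $(T,\Lambda)$-mediated} if every point of $M\setminus T$ is the average of two distinct points of $M$. The extreme points of $\conv(M)$ then lie in $T$, so $M\subseteq\conv(T)$. Up to halving, the case $\Lambda=\Z^n$ is the setting of \cite{re89}. The case $\Lambda=\Q^n$ is that of \cite{mw}.

\begin{example}\label{ex:simplex}
Let $\varepsilon_1,\ldots,\varepsilon_n$ be the unit vectors and let $e\ge1$. The set $\{u\in\N^n:\sum_iu_i=e\}$ is $(\{e\varepsilon_i\}_i,\Z^n)$-mediated, because a point with $u_i,u_j>0$ and $i\ne j$ is the average of $u\pm(\varepsilon_i-\varepsilon_j)$. Dropping a coordinate shows that $\{u\in\N^r:\sum_iu_i\le e\}$ is $(\{0\}\cup\{e\varepsilon_i\}_i,\Z^r)$-mediated.
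\end{example}

\begin{example}
The Motzkin polynomial has $T=\{(0,0),(2,1),(1,2)\}$ and $\beta=(1,1)$. No $(T,\Z^2)$-mediated set contains $\beta$. The set $T\cup\{(\frac12,1),\beta,(\frac32,1)\}$, taken from \cite{mw}, is $(T,\frac12\Z^2)$-mediated.
\end{example}

\subsection{Decomposing with binomial squares}
\begin{lemma}\label{lem:walk}
Let $T\subseteq\N^n$ be finite, and let $\beta$ be the average of two distinct points of a $(T,\Z^n)$-mediated set $M$. Then there is a convex combination $\beta=\sum_{\alpha\in T}\lambda_\alpha\alpha$ such that $\sum_\alpha\lambda_\alpha\x^{2\alpha}-\x^{2\beta}$ is a sum of binomial squares.
\end{lemma}
\begin{proof}
For each $u\in M\setminus T$ fix distinct $v_u,w_u\in M$ with average $u$. Consider the random walk that first goes from $\beta$ to one of the two given points, then goes from $u$ to $v_u$ or $w_u$, and stops on reaching $T$. Each choice has probability $\frac12$. The points reachable from any point of $M$ form a mediated set, which meets $T$. So the expected number of steps is finite.

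Let $\lambda_\alpha$ be the probability of stopping at $\alpha$. A step from $u$ to $v$ or $w$ preserves the expected position, and adds
\[
\tfrac12(\x^{2v}+\x^{2w})-\x^{2u}=\tfrac12(\x^v-\x^w)^2
\]
to the expectation of $\x^{2u}$. Summing over all steps proves the lemma.
\end{proof}

Let $H_e:=\sum_ix_i^{2e}$. The next lemma goes back to \cite{hur}.
\begin{lemma}\label{lem:hurwitz}
If $F$ is a form of degree $e\ge1$, then $\|F\|_1^2H_e-F^2$ is SOS.
\end{lemma}
\begin{proof}
Write $F=\sum_uF_u\x^u$. By Example \ref{ex:simplex} and Lemma \ref{lem:walk}, each $H_e-\x^{2u}$ is SOS. Moreover, with suitable signs,
\[
\|F\|_1\sum_u|F_u|\x^{2u}-F^2=\sum_{\{u,v\}}|F_uF_v|(\x^u\mp\x^v)^2,
\]
where the last sum runs over unordered pairs with $u\ne v$.
\end{proof}

\begin{theorem}[\citealp{re89,iw}]\label{thm:reznick}
A nontrivial nonnegative circuit polynomial $f=\sum_{\alpha\in T}c_\alpha\x^{2\alpha}-c\,\x^{2\beta}$ is SOS if and only if $\beta$ is the average of two distinct points of a $(T,\Z^n)$-mediated set. For $\beta\in\N^n$, this says that $\beta$ lies in such a set.
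\end{theorem}
\begin{proof}
Suppose $f=\sum_iF_i^2$. Let $\mathbf c(u)$ be the vector of the coefficients of $\x^u$ in the $F_i$, and let $M=\{u:\mathbf c(u)\ne0\}$. For $u\in\frac12\N^n$, the coefficient of $\x^{2u}$ in $f$ is
\[
\|\mathbf c(u)\|^2+\sum_{v\ne w,\ v+w=2u}\langle\mathbf c(v),\mathbf c(w)\rangle,
\]
where $\mathbf c(u)=0$ if $u\notin\N^n$. For $u\in M\setminus T$ this coefficient is at most $0$, so the sum has a nonzero term. Hence $M$ is mediated. For $u=\beta$ the coefficient is nonzero, and negative if $\beta\in\N^n$. Again the sum has a nonzero term.

Conversely, Lemma \ref{lem:walk} shows that $\sum_\alpha\lambda_\alpha\x^{2\alpha}-\x^{2\beta}$ is SOS, where the $\lambda_\alpha$ are the barycentric coordinates of $\beta$. Since $T$ is affinely independent, there are $t>0$ and $\xi\in\R_{>0}^n$ with $c_\alpha=t\lambda_\alpha\xi^{2\alpha}$ for all $\alpha$. Then $t\xi^{2\beta}=\Theta_f$, so rescaling the variables shows that $\sum_\alpha c_\alpha\x^{2\alpha}-\Theta_f\x^{2\beta}$ is SOS. After changing the sign of a variable if necessary, we have $0<c\le\Theta_f$. So $f$ is a convex combination of this polynomial and $\sum_\alpha c_\alpha\x^{2\alpha}$.
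\end{proof}

\section{Simulating computations with circuit polynomials}\label{sec:circuit}
A mediated set can pass from $u$ to $v$ only if it also contains the reflected point $2u-v$. We will build a simplex in which $u$ and $v$ encode consecutive stages of a computation, while the reflected point is led to the vertices by a short doubling chain. Throughout this section, $\kappa=9$ and $K=2^\kappa=512$.

\subsection{A simplex with a clock}
Let $L\ge2$. Denote the standard basis of $\Z^{L\kappa}$ by $e_s$ and $g_{s,j}$, where $s\in\Z_L$ and $2\le j\le\kappa$. Define
\begin{equation}\label{eq:clock}
g_{s,1}:=2e_s-e_{s+1},\qquad g_{s,\kappa+1}:=0,\qquad p_{s,j}:=2g_{s,j}-g_{s,j+1}\quad(1\le j\le\kappa).
\end{equation}
Put $\mu_t:=2^{-t-1}/(1-2^{-L})$ for $0\le t<L$. Then $\sum_t\mu_t=1$ and $\mu_t\le\frac23$. Telescoping gives
\begin{equation}\label{eq:bary}
g_{s,j}=\sum_{i=j}^\kappa2^{j-i-1}p_{s,i},\qquad
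e_s=\sum_{t=0}^{L-1}\mu_tg_{s+t,1}=\sum_{t=0}^{L-1}\sum_{j=1}^\kappa\mu_t2^{-j}p_{s+t,j}.
\end{equation}
So the $p_{s,j}$ form a basis of $\R^{L\kappa}$. Let $\Sigma$ be the simplex whose vertices are $0$ and the $p_{s,j}$. Each $e_s$ is interior to $\Sigma$, with barycentric coordinate $1/K$ at the vertex $0$.

\begin{lemma}\label{lem:clock}
If $v\in\Z^{L\kappa}$ and $e_s\pm v\in\Sigma$, then $v=0$ or $v=\pm(e_{s+1}-e_s)$.
\end{lemma}
\begin{proof}
By symmetry let $s=0$. Write $v=\sum_{t,j}\lambda_{t,j}p_{t,j}$. By \eqref{eq:bary}, the hypothesis means that
\[
|\lambda_{t,j}|\le\mu_t2^{-j}\quad\text{for all }t,j,\qquad\Bigl|\sum_{t,j}\lambda_{t,j}\Bigr|\le\frac1K.
\]
For $j\ge2$, the coordinate of $v$ at $g_{t,j}$ is $2\lambda_{t,j}-\lambda_{t,j-1}$. It is an integer of absolute value at most $\mu_t2^{2-j}<1$, so it vanishes. Hence $\lambda_{t,j}=2^{-j}m_t$ for some $m_t$ with $|m_t|\le\mu_t$, and
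\[
v=\sum_tm_tg_{t,1}=\sum_ta_te_t,\qquad a_t=2m_t-m_{t-1}\in\Z.
\]
For $1\le t<L$ we get $|a_t|\le4\mu_t\le\frac23\cdot2^{2-t}$. Thus $|a_1|\le1$, and $a_t=0$ for $t\ge2$. Finally,
\[
|a_0+a_1|=\Bigl|\sum_tm_t\Bigr|=\frac{K}{K-1}\Bigl|\sum_{t,j}\lambda_{t,j}\Bigr|<1,
\]
so $a_0=-a_1$.
\end{proof}

\subsection{Doubling systems}
We now attach counters to the clock.
\begin{definition}
A {\em doubling system} consists of a lattice $\Gamma$ with $K\Z^r\subseteq\Gamma\subseteq\Z^r$, given by generators, and vectors $\gamma_s\in\{-32,\ldots,32\}^r$ for $s\in\Z_L$. A {\em state} in {\em phase} $s$ is a pair $(s,y)$ with $y\in\N^r\cap(\gamma_s+\Gamma)$. A finite set $W$ of states is {\em stable} if each $(s,y)\in W$ does at least one of the following:
\begin{itemize}
\item it {\em splits}: $y=\frac12(y'+y'')$ for distinct $(s,y'),(s,y'')\in W$;
\item it {\em advances}: $(s+1,y')\in W$ for some $y'\le2y$.
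\end{itemize}
\end{definition}

\begin{lemma}\label{lem:transfer}
Given a doubling system and a state $(0,y_0)$ with $y_0\in\{1,\ldots,32\}^r$, put $n=L\kappa+r$. One can compute in polynomial time the vertex set $T\subseteq\N^n$ of an $n$-simplex and an interior point $\beta\in\N^n$, all with coordinates $O(n)$, such that:
\begin{enumerate}[(i)]
\item if $(0,y_0)$ lies in a stable set whose vectors have entries at most $32$, then $\beta$ lies in a $(T,\Z^n)$-mediated set;
\item if $\beta$ lies in a $(T,\Z^n)$-mediated set, then $(0,y_0)$ lies in a stable set.
\end{enumerate}
\end{lemma}
\begin{proof}
Define a homomorphism $\gamma:\Z^{L\kappa}\to\Z^r$ by
\[
\gamma(e_s)=\gamma_s,\qquad\gamma(g_{s,j})=2^{j-1}(2\gamma_s-\gamma_{s+1})\quad(2\le j\le\kappa).
\]
The second formula then holds for $j=1$ as well. We first work in the lattice
\[
\Lambda:=\{(z,y)\in\Z^{L\kappa}\times\Z^r:y-\gamma(z)\in\Gamma\}.
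\]
Let $T$ consist of $(0,0)$, the points $(p_{s,j},0)$, and the points $(0,64rK\varepsilon_i)$ for $1\le i\le r$. These are the vertices of an $n$-simplex contained in $\Sigma\times\R^r_{\ge0}$. They lie in $\Lambda$, since $\gamma(p_{s,j})=0$ for $j<\kappa$ and $\gamma(p_{s,\kappa})\in K\Z^r$. Let $\beta=(e_0,y_0)\in\Lambda$. Its barycentric coordinate at $(0,0)$ is at least $1/K-32r/(64rK)>0$. The others are positive by \eqref{eq:bary} and because $y_0$ has positive entries.

(i) Let $W$ be the stable set. Let $M$ consist of $T$ and the following points of $\Lambda$:
\begin{enumerate}[(a)]
\item $(e_s,y)$ for $(s,y)\in W$;
\item $(g_{s,j},2^{j-1}\bar y)$ for $1\le j\le\kappa$, where $\bar y=2y-y'\ge0$ and $(s,y),(s+1,y')\in W$;
\item $(0,Ku)$ for $u\in\N^r$ with $\sum_iu_i\le64r$.
\end{enumerate}
If $(s,y)$ splits, then $(e_s,y)$ is the average of two distinct points of type (a). If it advances to $(s+1,y')$, then $(e_s,y)$ is the average of $(e_{s+1},y')$ and $(g_{s,1},\bar y)$. For type (b), we have
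\[
(g_{s,j},2^{j-1}\bar y)=\tfrac12(p_{s,j},0)+\tfrac12(g_{s,j+1},2^j\bar y).
\]
For $j=\kappa$ the last point is $(0,K\bar y)$, which is of type (c) because the entries of $\bar y$ are at most $64$. Points of type (c) are handled by Example \ref{ex:simplex}. So $M$ is $(T,\Lambda)$-mediated and contains $\beta$.

(ii) Let $M\ni\beta$ be $(T,\Lambda)$-mediated. Since $M\subseteq\Sigma\times\R_{\ge0}^r$, the set $W=\{(s,y):(e_s,y)\in M\}$ consists of states. A point $(e_s,y)\in M$ is not in $T$, so it is the average of two distinct points of $M$. By Lemma \ref{lem:clock}, there are two possibilities. If both points have first component $e_s$, then $(s,y)$ splits. Otherwise they are $(e_{s+1},y')$ and $(g_{s,1},2y-y')$. Then $2y-y'\ge0$, and $(s,y)$ advances. So $W$ is stable.

It remains to identify $\Lambda$ with $\Z^n$. The dual lattice satisfies $K\Z^r\subseteq K\Gamma^*\subseteq\Z^r$. Hence the Hermite basis of $K\Gamma^*$ has entries in $[0,K]$, and it can be computed in polynomial time; see Chapters 4 and 5 of \cite{sch}. Let $A$ be the matrix with this basis as its rows. Then
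\[
(z,y)\mapsto\bigl(z,\,K^{-1}A(y-\gamma(z))\bigr)
\]
maps $\Lambda$ isomorphically onto $\Z^n$. The images of the points of $T$ have coordinates $O(r)$. A translation by an integer vector moves them into $\N^n$. Both operations preserve averages.
\end{proof}

\subsection{The procedure ${\tt Loop}$}
Consider a branching system with positions $\{0,1\}^m$, described by a CNF formula $\Phi$: the triple $(u;v^0,v^1)$ is a move if and only if $\Phi(u,v^0,v^1,w)$ holds for some bit vector $w$. We assume that each clause has at most three literals, on distinct variables. Algorithm \ref{alg:loop} plays this game with one more bit $c$. Informally, ${\tt Guess}(b)$ lets us choose the bit $b$, ${\tt Assert}(C)$ requires the clause $C$ to hold, and ${\tt Toss}$ forces us to continue with both values of $c$.

\begin{algorithm}
\caption{${\tt Loop}(\Phi)$}\label{alg:loop}
\begin{algorithmic}[1]
\STATE ${\tt Guess}(b)$ for each bit $b$ of $v^0,v^1,w$ in turn;
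\STATE ${\tt Assert}(C)$ for each clause $C$ of $\Phi$ in turn;
\STATE ${\tt Toss}$;
\STATE ${\tt Guess}(b)$ for each bit $b$ of $u$ in turn;
\STATE ${\tt Assert}(C)$ for each of the $4m$ three-literal clauses that express $u=v^c$;
\STATE go to Line 1;
\end{algorithmic}
\end{algorithm}

We turn this program into a doubling system. Let $\xi\in\Z^h$ list all the bits of the program, regarded as integer variables, and one further integer variable $\tau$. Put $\eta:=\tau-4c+2$. For an asserted clause $C$, let $q_C$ be the sum of its literals, where $\neg b$ is read as $1-b$. The {\em counters} are the affine functions
\[
\theta_b+b,\quad\theta_b+1-b,\qquad\theta_C+q_C,\qquad\theta_\tau\pm\tau,\qquad\theta_\eta\pm\eta,
\]
where $b$ runs over the bits and $C$ over the asserted clauses. Let $r$ be their number.

The constants $\theta$ are called {\em margins} and depend on the phase. Their default values are
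\[
\theta_b=\tfrac12,\qquad\theta_C=1,\qquad\theta_\tau=\tfrac34,\qquad\theta_\eta=4.
\]
Each instruction occupies consecutive phases, as shown in Table \ref{tab:margins}. We arrange the instructions cyclically in the order of Algorithm \ref{alg:loop}, starting at phase $0$, and let $L$ be the total number of phases.

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|ccccc}
instruction&margin&1st&2nd&3rd&4th&5th\\
\hline
${\tt Guess}(b)$&$\theta_b$&$1/2$&$3/4$&&&\\
\hline
${\tt Assert}(C)$&$\theta_C$&$1$&$-1/2$&$0$&&\\
\hline
&$\theta_c$&$1/2$&$3/4$&$1/2$&$1/2$&$1/2$\\
${\tt Toss}$&$\theta_\tau$&$3/4$&$3/2$&$5/2$&$5/2$&$5/2$\\
&$\theta_\eta$&$4$&$4$&$3/4$&$3/2$&$3$\\
\hline
\end{tabular}
\caption{The instructions take two, three and five phases. Unlisted margins have their default values.}\label{tab:margins}
\end{table}

Write four times the vector of counters in phase $s$ as $4B\xi+\gamma_s$. Here $B$ is an integer matrix of rank $h$ that does not depend on $s$, and $\gamma_s\in\{-32,\ldots,32\}^r$. Together with $\Gamma:=4B\Z^h+K\Z^r$, this defines a doubling system.

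Call $\xi$ {\em feasible} in phase $s$ if all counters are nonnegative. We then call the state $(s,4B\xi+\gamma_s)$ {\em legal} and denote it by $[s,\xi]$. In a legal state all bits lie in $\{0,1\}$, since $\theta_b<1$, and all counters are at most $8$. In the first phase of an instruction, $\xi$ is feasible if and only if its bits lie in $\{0,1\}$ and $\tau=0$, and then all counters are positive.

\begin{lemma}\label{lem:legal}
The legal states of a stable set form a stable set.
\end{lemma}
\begin{proof}
The vector of a legal state has entries at most $32$. Splitting or advancing from it leads to vectors with entries at most $64$. So it suffices to show that every state $(s,y)$ with entries at most $64$ is legal.

We have $y\equiv4B\xi+\gamma_s\pmod K$ for some $\xi\in\Z^h$. Each variable $\xi_i$ has a counter $\theta+\xi_i$ with $0<\theta\le\frac52$. Adding a multiple of $K/4$ to each $\xi_i$ preserves the congruence, and we use this to make it an equality at these counters. Then $|\xi_i|\le16$ for all $i$. So every counter has absolute value at most $4+16+64+2=86$. Since $4\cdot86+64<K$, the congruence is an equality in every entry.
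\end{proof}

\begin{lemma}\label{lem:loop}
Let $u_0\in\{0,1\}^m$. Let $\xi_0$ have $u=u_0$ and all other variables zero. If $u_0$ is winning, then $[0,\xi_0]$ lies in a stable set of legal states. Conversely, if $[0,\xi_0]$ lies in a stable set, then $u_0$ is winning.
\end{lemma}
\begin{proof}
An advance from $[s,\xi]$ to $[s+1,\xi']$ is possible exactly when no counter more than doubles. We use primes for phase $s+1$ and examine each kind of counter.

The counters of a bit $b$ allow it to keep its value if $\theta_b'\le2\theta_b$, which always holds. They allow it to change if and only if $1+\theta_b'\le2\theta_b$, which holds exactly when $\theta_b=\frac34$. In particular, at most one bit changes in an advance.

A clause counter with $\theta_C=\theta_C'=1$ therefore imposes no condition, since $1+q_C'\le2+q_C\le2(1+q_C)$.

For $\zeta\in\{\tau,\eta\}$, the counters $\theta_\zeta\pm\zeta$ impose the condition
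\begin{equation}\label{eq:pair}
|\zeta'-2\zeta|\le2\theta_\zeta-\theta_\zeta'.
\end{equation}

{\bf Suppose that $u_0$ is winning.} From any legal state in the first phase of an instruction, the following steps lead to the first phase of the next instruction.
\begin{itemize}
\item ${\tt Guess}(b)$: advance without change, then advance while giving $b$ any value. The counters of $\tau$ and $\eta$ stay constant, since $b\ne c$.
\item ${\tt Assert}(C)$, provided that $C$ holds: advance three times without change. The counter of $C$ takes the values $q_C+1$, $q_C-\frac12$, $q_C$, $q_C+1$. As $q_C\ge1$, it stays positive and never more than doubles.
\item ${\tt Toss}$: advance without change, and split into $\tau=1$ and $\tau=-1$. Both states are legal, since $|\eta|\le3$. From $\tau=\pm1$, advance to $\tau=\pm2$ and $c=(1\pm1)/2$, so that $\eta=0$. Advance twice without change, and then advance while resetting $\tau$ to $0$. In these five advances, \eqref{eq:pair} reads
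\[
\begin{array}{llllll}
\text{for }\tau:&0\le0,&0\le\frac12,&2\le\frac52,&2\le\frac52,&4\le\frac{17}4;\\[3pt]
\text{for }\eta:&2\le4,&2|\eta|\le\frac{29}4,&0\le0,&0\le0,&2\le2.
\end{array}
\]
\end{itemize}
Let $W_0\ni u_0$ be closed. For each $u\in W_0$, choose $v^0,v^1\in W_0$ and $w$ satisfying $\Phi$. Start from any legal state in phase $0$ with $u\in W_0$. Run once through ${\tt Loop}$, guessing these values in Line 1 and guessing $v^c$ in Line 4. Both branches return to a legal state in phase $0$ with $u\in W_0$. So the states visited in all these runs form a stable set.

{\bf Suppose that $[0,\xi_0]$ lies in a stable set $W$.} By Lemma \ref{lem:legal}, we may assume that all states of $W$ are legal. Say that an assignment of the bits {\em occurs} in phase $s$ if it is part of some $[s,\xi]\in W$.

A split cannot change a bit, since $0$ and $1$ are its extreme values. So among the states of $W$ with given phase and bits, the one with the largest $\tau$ cannot split and must advance. Thus an assignment occurring in phase $s$ also occurs in phase $s+1$, up to a change of the bit with margin $\frac34$ if there is one. In ${\tt Assert}(C)$, feasibility in the second phase forces $C$ to hold.

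Now take a state of $W$ in the first phase of ${\tt Toss}$. It has $\tau=0$ and must advance. By \eqref{eq:pair}, it arrives in the second phase with $\tau=0$. An advance from the second phase requires $\tau'=2\tau$ by \eqref{eq:pair}, and $\tau'=4c'-2$ by feasibility in the third phase. So it requires $\tau=2c'-1$, which excludes $\tau=0$. Our state must therefore split, necessarily into $\tau=1$ and $\tau=-1$. These two states cannot split. They advance, with $c'=1$ and $c'=0$ respectively. Hence both values of $c$ occur after ${\tt Toss}$, with the other bits unchanged.

Let $W_0$ be the set of values of $u$ that occur in phase $0$. Following ${\tt Loop}$ once from $u\in W_0$, we obtain $v^0,v^1,w$ satisfying $\Phi$ such that $v^0,v^1\in W_0$. So $W_0$ is closed, and it contains $u_0$.
\end{proof}

We can now prove the first main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main1}]
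Fix a language in EXPTIME and an input. Section \ref{sec:prelim} gives a branching system whose initial position is winning if and only if the input is in the language. Its positions are bit strings of polynomial length, and its moves are recognized by a Boolean circuit computable in polynomial time. Taking the gate values as $w$ gives the formula $\Phi$.

Apply Lemma \ref{lem:transfer} to the doubling system of ${\tt Loop}(\Phi)$ and the state $[0,\xi_0]$, and put $f=\sum_{\alpha\in T}\x^{2\alpha}-\x^{2\beta}$. This is a nontrivial circuit polynomial of degree $O(n^2)$. It is nonnegative, since $\Theta_f\ge1$. By Theorem \ref{thm:reznick} and Lemmas \ref{lem:transfer} and \ref{lem:loop}, it is SOS if and only if the input is in the language. This proves hardness. Applying the reduction to $\mathcal L_0$ gives the time bound.

For membership in EXPTIME, let $f$ be a nontrivial circuit polynomial. The common denominator of the $\lambda_\alpha$ has polynomially many bits. Raising \eqref{eq:theta} to this power decides nonnegativity in exponential time. Next list the exponentially many points of $\conv(T)\cap\Z^n$. As in \cite{re89}, repeatedly delete a point outside $T$ that is not the average of two distinct remaining points. No point of a mediated set is ever deleted, so what remains is the largest $(T,\Z^n)$-mediated set. Theorem \ref{thm:reznick} then decides whether $f$ is SOS.
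\end{proof}

\noindent{\bf Comparison with rational mediated sets.} For every lattice simplex with vertex set $T$ and every interior lattice point $\beta$, \cite{mw} construct in polynomial time a $(T,\Q^n)$-mediated set containing $\beta$. The proof above shows that deciding whether a $(T,\Z^n)$-mediated set contains $\beta$ is EXPTIME-complete. So their passage to rational exponents cannot be replaced by a better algorithm over the integers.

\section{Sums of squares of fixed degree}\label{sec:fixed}
A circuit polynomial of degree $d$ involves at most $d$ variables, so Theorem \ref{thm:main2} needs other polynomials. We keep the binomial squares, but let the midpoint relations hold modulo an ideal. We then remove the ideal.

\subsection{Binomial squares modulo an ideal}
Let $k\ge3$. A {\em $k$-block system} consists of a finite alphabet $\mathcal A$, a finite set $Q$ of controls, a map $\ell:Q\to\Z_k$, and a set of {\em rules}
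\[
\rho=(q,a,b,q_1,q_2)\in Q\times\mathcal A^2\times Q^2\quad\text{with }\ell(q_1)=\ell(q_2)=\ell(q)+1.
\]
It defines a branching system with positions $u=(q,\omega)\in Q\times\mathcal A^{\Z_k}$. If $\omega_{\ell(q)}=a$, the rule $\rho$ gives the move $(u;(q_1,\omega'),(q_2,\omega'))$, where $\omega'$ is $\omega$ with that entry replaced by $b$.

Take {\em tape variables} $x_{j,a}$ for $j\in\Z_k$ and $a\in\mathcal A$. We say that $x_{j,a}$ belongs to block $j$. Take {\em control variables} $z_q$ for $q\in Q$, and $z_{\rho,1},z_{\rho,2}$ for each rule. For a rule $\rho$ as above, with $j=\ell(q)$, define the quartic binomials
\begin{equation}\label{eq:gens}
p_{\rho,0}:=2z_q^2x_{j,a}^2-z_{\rho,1}z_{\rho,2}x_{j,b}^2,\qquad
p_{\rho,i}:=(z_{\rho,i}^2-z_{q_i}^2)x_{j,b}^2\quad(i=1,2).
\end{equation}
List all of them as $p_1,\ldots,p_l$, and let $I$ be the ideal that they generate. For a position $u=(q,\omega)$, put $X_\omega:=\prod_jx_{j,\omega_j}$ and $m_u:=z_qX_\omega$.

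\begin{lemma}\label{lem:complete}
If $u_0$ is winning, then $-m_{u_0}^2=\sigma+\sum_\nu p_\nu h_\nu$, where $\sigma$ is a sum of binomial squares and the $h_\nu$ are forms of degree $2k-2$ with $\sum_\nu\|h_\nu\|_1\le2$.
\end{lemma}
\begin{proof}
Let $W\ni u_0$ be closed. For each $u=(q,\omega)\in W$, choose a rule $\rho$ whose two successors $u_i=(q_i,\omega')$ lie in $W$. With $Y=\prod_{j\ne\ell(q)}x_{j,\omega_j}$, direct expansion gives
\[
\tfrac14(m_{u_1}^2+m_{u_2}^2)-m_u^2=\tfrac14(z_{\rho,1}-z_{\rho,2})^2X_{\omega'}^2-Y^2\bigl(\tfrac12p_{\rho,0}+\tfrac14p_{\rho,1}+\tfrac14p_{\rho,2}\bigr).
\]
Run the random walk on $W$ that starts at $u_0$ and goes from $u$ to $u_1$ or $u_2$ with probability $\frac12$ each. Put
\[
N_u:=\sum_{t\ge0}2^{-t}\Pr(\text{the walk is at $u$ at time $t$}).
\]
Multiply the identity for $u$ by $N_u$ and sum over $W$. The left side telescopes to $-m_{u_0}^2$. The norm bound follows from $\sum_uN_u=2$.
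\end{proof}

\begin{lemma}\label{lem:sound}
If $m_{u_0}^2+\sum_iB_i^2\in I$ for some forms $B_i$ of degree $k+1$, then $u_0$ is winning.
\end{lemma}
\begin{proof}
For a monomial $m$, let $\mathbf c(m)$ be the vector of its coefficients in the $B_i$. Setting all control variables to zero kills $I$ and $m_{u_0}$. So $\mathbf c(m)=0$ if $m$ contains no control variable.

For $q\in Q$, let $Z(q)$ consist of $z_q$ and all $z_{\rho,i}$ such that the control $q_i$ of $\rho$ equals $q$. Let $X$ be a monomial of degree $k$ in the tape variables. Say that a rule $\rho=(q,a,b,q_1,q_2)$ {\em applies} to $(q,X)$ if $x_{\ell(q),a}$ divides $X$. In that case put $X^\rho:=Xx_{\ell(q),b}/x_{\ell(q),a}$.

Define a linear functional $\varphi_{q,X}$ by its values on monomials. It equals $1$ on $z^2X^2$ for $z\in Z(q)$. It equals $2$ on $z_{\rho,1}z_{\rho,2}(X^\rho)^2$ for each rule $\rho$ that applies to $(q,X)$. It equals $0$ on all other monomials. By \eqref{eq:gens}, it vanishes on every monomial multiple of every generator, and hence on $I$. Therefore
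\begin{equation}\label{eq:phi}
\begin{aligned}
-\varphi_{q,X}(m_{u_0}^2)={}&\sum_{z\in Z(q)}\ \sum_{X'X''=X^2}\langle\mathbf c(zX'),\mathbf c(zX'')\rangle\\
&+4\sum_{\rho\text{ applies}}\ \sum_{X'X''=(X^\rho)^2}\langle\mathbf c(z_{\rho,1}X'),\mathbf c(z_{\rho,2}X'')\rangle,
\end{aligned}
\end{equation}
where $X',X''$ run over the monomials of degree $k$ in the tape variables.

Call $(q,X)$ {\em present} if $\mathbf c(zX)\ne0$ for some $z\in Z(q)$. We claim that $X$ then contains a variable from every block. Suppose that some present pair avoids block $j$. Among such pairs, first minimize the residue of $j-\ell(q)$ in $\{0,\ldots,k-1\}$, and then take $X$ lexicographically largest. Consider \eqref{eq:phi} for this pair.
\begin{itemize}
\item The left side is $0$, since $m_{u_0}$ meets every block.
\item In the first sum, $X'$ and $X''$ avoid block $j$. Unless both equal $X$, one of them is larger than $X$. So this sum equals $\sum_{z\in Z(q)}\|\mathbf c(zX)\|^2>0$.
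\item If a rule applies, then $\ell(q)\ne j$. So $X'$ avoids block $j$, and $q_1$ has a smaller residue than $q$. Hence the second sum is $0$.
\end{itemize}
This contradiction proves the claim.

Every present pair is thus of the form $(q,X_\omega)$. For $u=(q,\omega)$, equation \eqref{eq:phi} reduces to
\[
-\mathbf 1_{u=u_0}=\sum_{z\in Z(q)}\|\mathbf c(zX_\omega)\|^2+4\sum_{\rho\text{ applies}}\langle\mathbf c(z_{\rho,1}X_\omega^\rho),\mathbf c(z_{\rho,2}X_\omega^\rho)\rangle.
\]
If $u=u_0$ or $(q,X_\omega)$ is present, the last sum is negative. Then some rule has two present successors. So $u_0$ and the present positions form a closed set.
\end{proof}

\subsection{Conversion to a single polynomial}
Let $H_e$ be the sum of the $2e$-th powers of all tape and control variables. With new variables $s_1,\ldots,s_l,t_1,t_2$, define
\begin{equation}\label{eq:f}
f:=t_1^4t_2^2\sum_\nu s_\nu^2p_\nu^2+t_1^2t_2^4\sum_\nu(s_\nu-1)^2+t_2^2H_{2k-2}+9t_1^2H_{2k+2}-t_1^2t_2^2m_{u_0}^2.
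\end{equation}
This integer polynomial has degree $4k+6$.

\begin{lemma}\label{lem:single}
The polynomial \eqref{eq:f} is SOS if and only if $u_0$ is winning.
\end{lemma}
\begin{proof}
If $u_0$ is winning, take $\sigma$ and the $h_\nu$ from Lemma \ref{lem:complete}. Then
\begin{align*}
f={}&t_2^2\sum_\nu\bigl(t_1^2s_\nu p_\nu+\tfrac12h_\nu\bigr)^2+t_1^2\sum_\nu\bigl(t_2^2(s_\nu-1)-\tfrac12p_\nu h_\nu\bigr)^2+t_1^2t_2^2\sigma\\
&+t_2^2\Bigl(H_{2k-2}-\tfrac14\sum_\nu h_\nu^2\Bigr)+t_1^2\Bigl(9H_{2k+2}-\tfrac14\sum_\nu p_\nu^2h_\nu^2\Bigr).
\end{align*}
Since $\|p_\nu\|_1\le3$, we have $\sum_\nu\|h_\nu\|_1^2\le4$ and $\sum_\nu\|p_\nu h_\nu\|_1^2\le36$. So the last two brackets are SOS by Lemma \ref{lem:hurwitz}.

Conversely, suppose $f=\sum_iF_i^2$. Project $\frac12\New(f)$ onto the exponents $(e_1,e_2)$ of $t_1,t_2$. The image lies in the square $|e_1-1|+|e_2-1|\le1$, which contains five lattice points. Hence
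\[
F_i=t_1^2t_2A_i+t_2C_i+t_1t_2^2A_i'+t_1C_i'+t_1t_2B_i,
\]
with coefficients free of $t_1,t_2$. By inspection of \eqref{eq:f}, the total degree in the tape and control variables equals
\[
(k+1)-(k-3)(e_1-1)-(k+1)(e_2-1)
\]
on all of $\frac12\New(f)$. So $B_i$ is homogeneous of degree $k+1$ in these variables. Comparing the coefficients of $t_1^4t_2^2$, $t_1^2t_2^4$ and $t_1^2t_2^2$ gives
\begin{gather}
\sum_iA_i^2=\sum_\nu s_\nu^2p_\nu^2,\qquad\sum_i(A_i')^2=\sum_\nu(s_\nu-1)^2,\label{eq:ends}\\
-m_{u_0}^2=\sum_i\bigl(B_i^2+2A_iC_i+2A_i'C_i'\bigr).\label{eq:middle}
\end{gather}

The first equation in \eqref{eq:ends} is homogeneous of degree two in the $s_\nu$. So $A_i=\sum_\nu s_\nu A_{i,\nu}$, where $A_{i,\nu}$ is free of $s_1,\ldots,s_l$, and $\sum_iA_{i,\nu}^2=p_\nu^2$.

Every irreducible factor of $p_\nu$ has degree one in some variable. Indeed, $p_{\rho,1}$ and $p_{\rho,2}$ are products of linear forms, and $p_{\rho,0}$ is linear in $z_{\rho,1}$ with a monomial as leading coefficient. Such a factor changes sign, so it divides every polynomial that vanishes on its real zeros; see Theorem 4.5.1 of \cite{bcr}. In particular, it divides all $A_{i,\nu}$. Cancelling its square and repeating, we find that $p_\nu$ divides all $A_{i,\nu}$.

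Now set all $s_\nu=1$. Then $A_i\in I$, and $A_i'=0$ by the second equation in \eqref{eq:ends}. So \eqref{eq:middle} gives the hypothesis of Lemma \ref{lem:sound}.
\end{proof}

\subsection{Time complexity}
\begin{proof}[Proof of Theorem \ref{thm:main2}]
Fix an alternating machine that decides $\mathcal L_0$ in space $O(m)$, normalized as in Section \ref{sec:prelim}. Given $d\ge18$, put $k=\lfloor(d-6)/4\rfloor$. Then $k\ge3$ and $4k+6\le d\le7k$.

For an input of length $m$, pad the tape and cut it into $k$ blocks of equal length. Let $\mathcal A$ be the set of possible contents of a block, so that $\#\mathcal A=2^{O(m/k+1)}$. A control consists of a machine state, a head position and an index $\ell\in\Z_k$. Every rule increases $\ell$ by one. If the head is outside block $\ell$, there is one rule for each block content, and it changes nothing else. If the head is inside block $\ell$, the rules carry out the moves of the configuration. This is possible because the two successors in a move have the same tape.

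We obtain a $k$-block system with $O(k(m+k)\,\#\mathcal A)$ controls and rules. A closed set of configurations, with all values of $\ell$ attached, is closed in this system. Conversely, the configurations in a closed set of this system form a closed set, since $\ell$ reaches the block of the head within $k$ steps. So the initial position is winning if and only if the input lies in $\mathcal L_0$. By Lemma \ref{lem:single}, this holds if and only if the polynomial \eqref{eq:f} is SOS.

That polynomial has degree at most $d$. For fixed $k$, it can be written down in time $O(2^{Cm/k})$, where $C$ does not depend on $k$. Put $\delta=1/(7C)$, and choose $d_0\ge18$ so that $k\ge C$ whenever $d\ge d_0$. An SOS test running in time $O(N^{\delta d})$ would decide $\mathcal L_0$ in time
\[
O\bigl(2^{Cm/k}+2^{C\delta dm/k}\bigr)=O(2^m),
\]
which is impossible.
\end{proof}

\begin{remark}
Both theorems apply to the SOS relaxation $\xi_{sos}(f):=\sup\{\xi\in\R:f-\xi\text{ is SOS}\}$. Our polynomials have even degree, so homogenizing them does not affect whether they are SOS. For a form $f$ of positive degree, $\xi_{sos}(f)$ equals $0$ if $f$ is SOS and $-\infty$ otherwise. Hence the same lower bounds hold for distinguishing these two values.
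\end{remark}

\begin{remark}
Lemmas \ref{lem:complete} and \ref{lem:sound} also give a lower bound for a fixed level of the constrained SOS hierarchy. An identity $-m_{u_0}^2=\sigma+\sum_\nu p_\nu h_\nu$, with $\sigma$ SOS and all summands of degree at most $2k+2$, exists if and only if $u_0$ is winning. For the forward direction, take the homogeneous part of top degree. So deciding whether a certificate of degree $d$ exists modulo quartic binomial equations also requires time $N^{\Omega(d)}$.
\end{remark}

\section{Conclusions}
Mediated sets in a suitable lattice can simulate alternating computation. As a result, recognizing sums of squares is EXPTIME-complete for circuit polynomials, and it requires time $N^{\Omega(d)}$ in fixed degree $d$. Every polynomial-time SOS test for sparse polynomials must therefore give a wrong answer, or none, on some input.

For general polynomials, applying the algorithm of \cite{can} to the Gram matrix equations gives an upper bound of exponential space. We do not know whether the general problem lies in EXPTIME. We have also not tried to optimize the constant $\delta$ in Theorem \ref{thm:main2}.

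Our lower bounds concern exact membership in the SOS cone. It would be interesting to know how much of them survives when the input is promised to be either in the cone or far from it. The case of a fixed number of variables with binary exponents also remains to be studied.

\end{document}
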